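\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,enumerate,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\hA}{\widehat{\mathcal A}}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Matrix Factorizations with Few Squares in Several Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The size of the factor in the multivariate matrix Fej\'er-Riesz theorem
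is bounded independently of the degree. Every strictly positive
$n\times n$ trigonometric polynomial in $d$ variables is shown to equal
$P^*P$ for a polynomial $P$ with $2n+3d-2$ rows. Three hermitian squares
therefore suffice once $n\ge 3d-2$, and examples show that neither
``three'' nor the coefficient of $n$ can be lowered. A generic strictly
positive polynomial is shown to be a single hermitian square plus a
term whose rank is bounded in terms of $d$ alone.
\end{abstract}

\maketitle

\section{Introduction}

A trigonometric polynomial which is nonnegative on the unit circle $\T$
is the squared modulus of an analytic polynomial. This is the
Fej\'er-Riesz theorem. It holds also for matrix coefficients and, by
Rosenblum \cite{Ro}, for operator coefficients: $Q=P^*P$ with $P$ square,
outer, and of the same degree as $Q$. Dritschel and Woerdeman \cite{DW}
proved this by Schur complements and characterized the polynomials in
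several variables which have a single outer factor; stable factors in two
variables were treated by Geronimo and Woerdeman \cite{GW}. Such
polynomials are exceptional, since a single square already forces
$\det Q=|\det P|^2$.

In general one must allow a sum
\begin{equation}\label{sos}
 Q(z)=\sum_{i=1}^k P_i(z)^*P_i(z),\qquad z\in\T^d,
\end{equation}
with analytic polynomials $P_i$ of the same size as $Q$. Dritschel
\cite{Dr1} showed that every strictly positive $Q$ has this form (the
scalar case also follows from \cite{Sm}). Semidefinite polynomials have
it in two variables, by Scheiderer \cite{Sc} for scalars, and by
\cite{Dr2} with its addendum \cite{DKMV} for matrices. These results
leave open how much of the one variable theorem survives, because the
number of squares they supply, like that in \cite{GL}, depends on the
polynomial. On an infinite dimensional space any finite sum can be
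rewritten as one square, so the question concerns $n\times n$ matrices.
Stacking the $P_i$, we may ask more precisely for the number $r$ of rows
needed in a factorization $Q=P^*P$. For real matrices in one variable the
answer is $n+1$ \cite{HS}. In several variables the classical uniform
bounds, due to Pfister \cite{Pf} and Mah\'e \cite{Ma}, are exponential
in $d$ and allow denominators. Without denominators and without strict
positivity there is no bound for $d\ge3$, even among scalar sums of
squares \cite{CDLR}.

We show that strict positivity is all that is needed. Every strictly
positive $n\times n$ trigonometric polynomial in $d$ variables has a
polynomial factor with
\begin{equation}\label{always}
 r=2n+3d-2
\end{equation}
rows (Theorem \ref{main1}). Thus $k=3$ works in \eqref{sos}, in any
number of variables, as soon as $n\ge3d-2$; and $k=3d$ works for all
$n$. Two squares do not suffice when $n\le2^{d-2}$ is odd and $d\ge3$,
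and the coefficient of $n$ in \eqref{always} is the best that holds in
all dimensions (Theorem \ref{lower}).

What makes $2n$ rows necessary is a large drop in the rank of $Q$ at
complex points off the torus. If $\nu(Q)$ is the largest dimension of
$\ker Q(z)$ for $z\in(\C\setminus\{0\})^d$, then
\begin{equation}\label{generic}
 r=n+\nu(Q)+C_d
\end{equation}
rows suffice, where $C_d$ depends only on $d$ (Theorem \ref{main2}).
Generically $\nu(Q)\le\sqrt d$. So for generic $Q$ the single square of
the one variable theorem persists, up to a remainder whose rank is
bounded independently of both the size and the degree of $Q$.

The proof starts from the continuous dependence of the outer factor in
the last variable on the other variables. By approximation we separate
this factor from the finitely many non-outer ones, and a product over
all of them yields an exact polynomial identity. This lets us border $Q$
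to a matrix whose determinant does not involve the last variable, and
such a matrix is factored exactly by a finite section of its Toeplitz
operator. The resulting factor has denominators in the other variables.
We remove them one variable at a time with rational unitary matrices,
without adding rows. This last step is modelled on Kneser's use of
strong approximation for definite quadratic forms \cite{Kn}.

Section 2 collects the algebraic tools. Section 3 treats factorization
in one variable with the others as parameters. The bounds \eqref{always}
and \eqref{generic} are proved in Section 4, and Section 5 contains the
examples.

\section{Auxiliary results on hermitian forms}

Fix $d\ge2$. For $0\le j\le d$ let
$\cL_j=\C[z_1^{\pm1},\ldots,z_j^{\pm1}]$, and put $\cL=\cL_d$. Let $\cR_j$
be the ring of quotients $p/q$, where $p,q\in\cL_j$ and $q$ has no zeros
on $\T^j$. One may always take $q>0$ on $\T^j$, and every element of
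$\cR_j$ without zeros on $\T^j$ is a unit. Note that $\cR_0=\C$. Matrices
over these rings carry the involution $F^*(z)=F(1/\bar z)^*$, which is the
pointwise adjoint on the torus. \emph{Strictly positive} means positive
definite at every point of the torus. We write $A\cong B$ if $A=G^*BG$
with $G$ invertible over the ring at hand. Factors will be Laurent
polynomials; multiplication by a monomial makes them analytic.

\emph{Generic} means outside a proper algebraic subset. The hermitian
matrices, the unitary matrices, and the pairs $(C^*,C)$ are Zariski dense
in the corresponding complex spaces, so generic choices can be made among
them. By the Nullstellensatz, a matrix over a finitely generated
$\C$-algebra is left invertible if it has full column rank at every
point.

\begin{lemma}\label{gp}
Let $A,B,D$ be matrices of regular functions on a complex affine
algebraic set $Z$ of dimension at most $d$, with $\rank A\ge\alpha$ and
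$\rank B\ge\beta$ everywhere. If $0\le\rho<\min(\alpha,\beta)$ and
$(\alpha-\rho)(\beta-\rho)>d$, then for a generic constant matrix $C$ we
have $\rank(D+ACB)>\rho$ everywhere on $Z$. In particular, for generic
$C$ this rank is everywhere at least $\min(\alpha,\beta)-d$.
\end{lemma}

\begin{proof}
At each point of $Z$, some $\alpha\times\beta$ submatrix of $D+ACB$ is a
surjective affine function of $C$. The $C$ for which it has rank at most
$\rho$ form a set of codimension $(\alpha-\rho)(\beta-\rho)>\dim Z$. So
the set of bad pairs $(z,C)$ has smaller dimension than the space of all
$C$.
\end{proof}

Over a field, the next lemma is Pfister's composition of sums of squares
(see \cite{Pf}). We need it without poles on the torus.

\begin{lemma}\label{pfister}
Let $b=\beta^*\beta$ be strictly positive, where $\beta\in\cR_j^k$ and
either $k=1$ or $2k-1>j$. For every $a\ge1$ there is an
$(a+k-1)\times a$ matrix $T$ over $\cR_j$ with $T^*T=bI_a$.
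\end{lemma}

\begin{proof}
We first arrange that all entries of $\beta$ are units. This is automatic
if $k=1$. Otherwise the range of $\beta/\|\beta\|$ on $\T^j$ is a closed
null set in the sphere, so it omits $-e$ for some unit vector $e$ with
no zero entry. Let $\rho$ be a real trigonometric polynomial close to
$\|\beta\|$, and put
\[
 v=\beta+\rho e,\qquad \mu=\tfrac12v^*v+i\im(v^*\beta),\qquad
 U=I-\mu^{-1}vv^* .
\]
Then $v$ has no zeros on $\T^j$, and $U$ is unitary over $\cR_j$ because
$\mu+\mu^*=v^*v$. For $\rho=\|\beta\|$ these formulas would give
$\mu=v^*\beta$ and $U\beta=-\|\beta\|e$. So for $\rho$ close enough the
entries of $U\beta$ are units, and we replace $\beta$ by $U\beta$.

Next, $bI_s\cong I_s$ whenever $s\ge k$ is a power of two. This is clear
for $k=1$. Otherwise split the sum as $b=b_1+b_2$, each part having
between $1$ and $s/2$ terms. The basis $(1,1)$, $(b_2,-b_1)$ shows that
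$b_1\oplus b_2\cong b\oplus bb_1b_2$. By induction on $s$,
\[
 I_s\cong b_1I_{s/2}\oplus b_2I_{s/2}
 \cong b\,(I_{s/2}\oplus b_1b_2I_{s/2})\cong bI_s .
\]

Finally we use induction on $a+k$, adding zero rows when necessary. Let
$s$ be the largest power of two not exceeding $\max(a,k)$. If $a,k>s$,
then $2s\le a+k-1$, and we take $a$ columns of a square factor of
$bI_{2s}$. If $k\le s\le a$, take the direct sum of a square factor of
$bI_s$ and a factor of $bI_{a-s}$. If $a\le s<k$, write $b=b_1+b_2$ with
$s$ and $k-s$ terms, and stack factors of $b_1I_a$ and $b_2I_a$ having
$s$ and $a+k-s-1$ rows.
\end{proof}

\begin{lemma}\label{universal}
Let $\cS$ be a commutative noetherian $\R$-algebra of dimension at most
$\delta$. Suppose that over the residue field of each prime ideal, every
quadratic form in more than $u$ variables has a nontrivial zero. Let
$f_1,\ldots,f_N\in\cS$, where no prime ideal contains more than $c$ of
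the $f_i$ and $N\ge(\delta+1)(u+c+1)$. Then every element of $\cS$ has
the form $\sum f_iy_i^2$ with $y_i\in\cS$.
\end{lemma}

\begin{proof}
Use induction on $\delta$, starting with the zero ring at $\delta=-1$.
Let $\varphi(x,y)=\sum_{i\le u+c+1}f_ix_iy_i$, and let $\Sigma$ be the set
of elements lying in no minimal prime. The ring $\Sigma^{-1}\cS$ is a
finite product of artinian local rings. In each of them, $u+1$
coefficients of $\varphi$ are units. The corresponding subform has a
nontrivial zero over the residue field, and so by Hensel's lemma it
contains a hyperbolic plane. Clearing denominators gives vectors $e,e'$
over $\cS$ with
\[
 \varphi(e,e)=\varphi(e',e')=0,\qquad s:=2\varphi(e,e')\in\Sigma .
\]
The values of the form at $\alpha e+e'$, $\alpha\in\cS$, fill the ideal
$s\cS$. Since $\dim\cS/s\cS\le\delta-1$, the remaining terms represent
every class modulo $s$.
\end{proof}

Now let $\cS$ be a commutative $\C$-algebra with involution. For
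$e,y\in\cS^r$ and $\mu\in\cS$ with $e^*e=e^*y=0$ and $\mu+\mu^*=y^*y$,
the \emph{Eichler transformation} (cf.\ \cite{Ei})
\[
 E(e,y,\mu)=I+ey^*-ye^*-\mu ee^*
\]
is unitary. Whenever we use this notation these conditions are
understood. Direct multiplication gives
\begin{equation}\label{rules}
\begin{split}
 E(e,y,\mu)E(e,y',\mu')&=E(e,y+y',\mu+\mu'+y^*y'),\\
 U E(e,y,\mu)U^*&=E(e,Uy,\mu)\qquad(U\text{ unitary},\ Ue=e).
\end{split}
\end{equation}
The following is a form of the usual stable range argument for unitary
groups.

\begin{lemma}\label{normal}
Suppose $\cS$ is noetherian of dimension at most $d-1$, and $a=n+d$. Let
$e_1,e_1',\ldots,e_a,e_a'\in\cS^r$ satisfy
\begin{equation}\label{hyp}
 e_i^*e_l=e_i'^*e_l'=0,\qquad e_i^*e_l'=\delta_{il}.
\end{equation}
Let $P$ be an $r\times n$ matrix such that
$\mathrm{col}(e_i'^*P)_{i=1}^a$ is left invertible, and put
$(Q_{il})=P^*P$. Then there is a product $g$ of transformations
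$E(e,y,\mu)$, each with $e\in\{e_i,e_i'\}$ and $y\perp e_i,e_i'$ for some
$i$, such that $gP$ has the columns
\begin{equation}\label{nf}
 e_l+\tfrac12Q_{ll}e_l'+\sum_{i<l}Q_{il}e_i',\qquad l=1,\ldots,n.
\end{equation}
\end{lemma}

\begin{proof}
For $i\ne l$, applying $E(e_i,c^*e_l',0)$ to $P$ adds $c$ times row $l$ of
$\mathrm{col}(e_i'^*P)$ to row $i$. By Bass's theorem \cite{Ba}, a left
invertible column of length at least $\dim\cS+2$ can be reduced to the
first basis vector by such operations. Since $a-n+1=d+1$, we can do this
for one column after another and reach
$\mathrm{col}(e_i'^*P)=\binom{I_n}{0}$. The columns of $P$ are then
$p_l=e_l+w_l$, with $w_l$ orthogonal to every $e_i'$.

For $l=1,\ldots,n$ in turn, apply $E(e_l',y,\mu)$ with
$y=w_l-\sum_{i\le l}(e_i^*w_l)e_i'$. This fixes the columns already
treated, adds multiples of $e_l'$ to the later ones, and carries $p_l$
into $e_l+\mathrm{span}(e_1',\ldots,e_l')$. The skew part of $\mu$ is
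free, and we use it to make the coefficient of $e_l'$ hermitian. As $P^*P$
has not changed, the coefficients must be those in \eqref{nf}.
\end{proof}

\section{One variable factorization with parameters}

In this section $0\le j<d$, $w=z_{j+1}$ and $\cD=\cR_j[w^{\pm1}]$. We
regard $\zeta\in\T^j$ as a parameter, and write $F(1)$ for the result of
setting $w=1$ in $F$.

\begin{lemma}\label{norm}
If $F\in\cD$ is strictly positive, then there are $x\in\cD$ and a strictly
positive $b\in\cR_j$ such that $F$ divides $x^*x+b$ in $\cD$.
\end{lemma}

\begin{proof}
Write $F=\sum_{k=-m}^mF_kw^k$ with $m\ge1$, and set
\[
 f(t)=F(1)^{-1}\sum_{k=-m}^mF_k\,(t-i)^{m+k}(t+i)^{m-k}.
\]
This is a monic polynomial of degree $2m$ with hermitian coefficients in
$\cR_j$. For each $\zeta$ it is positive on $\R$, so exactly $m$ of its
roots lie in the upper half plane. In $\cD/F\cD$ the element $1-w$ is
invertible, since it divides $F(1)$, and $t=i(1+w)/(1-w)$ is a hermitian
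root of $f$. It is therefore enough to find $x\in\cR_j[t]$ with
$x^*x\equiv-b$ modulo $f$, where $t^*=t$.

Given $\varepsilon>0$, there is a symmetric polynomial $\gamma$ in $m$
variables over $\cL_j$ with the following property. For every $\zeta$ and
every selection of $m$ of the $2m$ roots of $f$, the value of $\gamma$ is
within $\varepsilon$ of $-1/2$ if all selected roots lie in the upper half
plane, and within $\varepsilon$ of $1/2$ otherwise. Indeed, for a single
$\zeta$ this is interpolation at finitely many unordered $m$-tuples. By
continuity of the roots, the interpolant also works near $\zeta$. We
combine finitely many interpolants by a partition of unity, and
approximate the resulting coefficients by trigonometric polynomials.

Let $\lambda_1,\ldots,\lambda_{2m}$ be hermitian indeterminates, with
elementary symmetric functions $\sigma=(\sigma_1,\ldots,\sigma_{2m})$.
For each $m$-element set $J\subset\{1,\ldots,2m\}$ put
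\[
 c_J=\gamma(\lambda_J)+\gamma(\lambda_{J^c})^*,
 \qquad\text{so that}\qquad c_J^*=c_{J^c}.
\]
The product $\Xi=\prod_{J\ni1}c_J$ is symmetric in
$\lambda_2,\ldots,\lambda_{2m}$. Hence it belongs to the ring
$\cR_j[\sigma][\lambda_1]$, which is
$\cR_j[\sigma][t]/(\prod_l(t-\lambda_l))$. Moreover
\[
 \Xi^*\Xi=\prod_Jc_J\in\cR_j[\sigma].
\]
Specialize $\sigma$ so that $\prod_l(t-\lambda_l)$ becomes $f$. We obtain
$x\in\cR_j[t]$ and a hermitian $b\in\cR_j$ with $x^*x\equiv-b$ modulo $f$,
and $-b(\zeta)$ is the product of the $c_J$ evaluated at the roots of $f$.
The conjugates of the roots $\lambda_{J^c}$ form another selection of
roots, and they all lie in the upper half plane exactly when the roots
$\lambda_J$ do. Thus one $c_J$ is within $2\varepsilon$ of $-1$ and all
the others are within $2\varepsilon$ of $1$. For small $\varepsilon$ it
follows that $b$ is strictly positive.
\end{proof}

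The next lemma is a version with parameters of Harder's theorem that
unimodular forms over a polynomial ring in one variable over a field are
constant (see \cite[Chapter VII]{La}).

\begin{lemma}\label{toeplitz}
If $\Lambda$ is a strictly positive matrix over $\cD$ whose determinant
does not depend on $w$, then $\Lambda\cong\Lambda(w_0)$ over $\cD$ for
every $w_0\in\T$.
\end{lemma}

\begin{proof}
Let $\Lambda=\sum_{|k|\le m}\Lambda_kw^k$ have size $N$, and put $L=Nm$.
The Toeplitz matrix $(\Lambda_{k-l})_{k,l=0}^L$ is strictly positive, hence
invertible over $\cR_j$. Define $X=\sum_{l=0}^LX_lw^l$ over $\cD$ by
\begin{equation}\label{section}
 \sum_{l=0}^L\Lambda_{k-l}X_l=\delta_{k0}I,\qquad k=0,\ldots,L.
\end{equation}
Fix $\zeta$. By the matrix Fej\'er-Riesz theorem,
$\Lambda=\Theta^*\Theta$ with $\Theta$ outer of degree at most $m$. The
polynomial $\det\Theta$ has no zeros in the open disk and constant modulus
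on the circle, so it is constant. Hence $\Theta^{-1}\Theta(0)^{*-1}$ is a
polynomial of degree at most $L$. Multiplying it on the left by $\Lambda$
gives $\Theta^*\Theta(0)^{*-1}$, which is $I$ plus negative powers of $w$.
So it solves \eqref{section} and equals $X$.

It follows that $\det X$ and $X^*\Lambda X$ do not depend on $w$, and that
$\det X$ is a unit. Therefore
$\Lambda\cong X^*\Lambda X=X(w_0)^*\Lambda(w_0)X(w_0)\cong\Lambda(w_0)$.
\end{proof}

{\bf Remark.} The matrix $X_0^{-1}=\Theta(0)^*\Theta(0)$ is the Schur
complement $S(T_\Lambda;0)$ of \cite{DW}. The hypothesis on the determinant
ensures that it is attained on a finite section, and so is rational in the
parameters.

\begin{proposition}\label{two}
Let $Q$ be a strictly positive $n\times n$ matrix over $\cD$. There are a
strictly positive $b\in\cR_j$ and a left invertible $2n\times n$ matrix $S$
over $\cD$ such that $Q=S^*(I_n\oplus bI_n)S$.
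\end{proposition}

\begin{proof}
The matrix $Q'=\frac14(|1+w|^2Q(1)+|1-w|^2I)$ is strictly positive, with
$Q'(1)=Q(1)$ and $Q'(-1)=I$. Apply Lemma \ref{norm} to $F=\det Q\det Q'$.
For $H=Q$ and $H=Q'$ the matrix
\[
 \Lambda_H=\begin{pmatrix}H&xI\\x^*I&(x^*x+b)H^{-1}\end{pmatrix}
\]
has entries in $\cD$. Its Schur complement in the lower right corner is
$bH^{-1}$, so it is strictly positive with determinant $b^n$. By Lemma
\ref{toeplitz},
\[
 \Lambda_Q\cong\Lambda_Q(1)=\Lambda_{Q'}(1)\cong\Lambda_{Q'}(-1)
 \cong I_n\oplus bI_n .
\]
Let $S$ consist of the first $n$ columns of the matrix implementing this
congruence.
\end{proof}

\begin{corollary}\label{regular}
Put $k_j=\max(j,1)$.
\begin{enumerate}[(i)]
\item Every strictly positive $b\in\cR_j$ equals $\beta^*\beta$ for some
$\beta\in\cR_j^{k_j}$. For each $a$ there is a matrix $T$ over $\cR_j$ with
$a+k_j-1$ rows and $T^*T=bI_a$.
\item Every strictly positive $n\times n$ matrix over $\cD$ equals $P^*P$
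for a left invertible matrix $P$ over $\cD$ with $2n+k_j-1$ rows.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion of (i) implies the second by Lemma \ref{pfister}, and
then (ii) follows from Proposition \ref{two} with $P=(I_n\oplus T)S$. The
first assertion is trivial for $j=0$. For $j\ge1$ write $b=pq/q^2$ with
$p,q\in\cL_j$ strictly positive. Factor $pq$ by the Fej\'er-Riesz theorem
if $j=1$, and by the scalar case of (ii) for $j-1$ if $j\ge2$.
\end{proof}

\section{Multivariate polynomial factorization}

Let $\cA_j=\cR_j[z_{j+1}^{\pm1},\ldots,z_d^{\pm1}]$. Corollary
\ref{regular} provides a factor over $\cA_{d-1}$, and we want one over
$\cA_0=\cL$. We begin by preparing the passage from $\cA_{j+1}$ to $\cA_j$.

Fix $0\le j\le d-2$, write $\cA=\cA_j$, and keep the notation
$\cD=\cR_j[z_{j+1}^{\pm1}]$. Put
\[
 k=k_j\le d-1,\qquad a=n+d,\qquad r=2a+d-2=2n+3d-2 .
\]
Let $\tau\in\cL_{j+1}$ be strictly positive and not a unit of $\cA$. Denote
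the $\tau$-adic completion of $\cA$ by $\hA$, and put $\cK=\hA[1/\tau]$. We
have $\hA/\tau^m\hA=\cA/\tau^m\cA$, and $\tau$ is not a zero divisor in
$\hA$. Hence, inside $\cK$,
\begin{equation}\label{intersect}
 \cA[1/\tau]\cap\hA=\cA .
\end{equation}
The ring $\hA$ is noetherian of dimension at most $d$, and all its maximal
ideals contain $\tau$. Consequently $\dim\cK\le d-1$.

By Lemma \ref{norm} we can write $x^*x=-b(1-\tau h)$, where $x,h\in\cD$,
$h=h^*$, and $b\in\cR_j$ is strictly positive. The binomial series defines
the hermitian element $\omega=(1-\tau h)^{-1/2}$ of $\hA$. Let
$\delta_1,\ldots,\delta_a$ be the first $a$ standard basis vectors of
$\cA^r$. Since $r-a\ge a+k-1$, Corollary \ref{regular}(i) gives mutually
orthogonal vectors $t_1,\ldots,t_a$ over $\cR_j$, supported in the other
coordinates, with $t_i^*t_i=b$. Then
\begin{equation}\label{pairs}
 e_i=t_i+x\omega\delta_i,\qquad e_i'=(t_i-x\omega\delta_i)/(2b)
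\end{equation}
lie in $\hA^r$ and satisfy \eqref{hyp}. They have the same span as
$\delta_i,t_i$.

Let $\Gamma$ be the group of unitary $r\times r$ matrices over
$\cA[1/\tau]$. Let $\overline\Gamma$ be its closure in the unitary group
over $\cK$: it consists of those unitary $g$ for which, given any $m$, there
is $\gamma\in\Gamma$ with all entries of $\gamma-g$ in $\tau^m\hA$. This is
again a group.

\begin{proposition}\label{approx}
The group $\overline\Gamma$ contains every $E(e,y,\mu)$ over $\cK$ for which
$e\in\{e_i,e_i'\}$ and $y\perp e_i,e_i'$.
\end{proposition}

\begin{proof}
We may assume $i=a$. Let $\cM$ be the orthogonal complement of
$\delta_a,t_a$ in $\cA^r$. It is an orthogonal direct summand, defined over
$\cR_j$, and it contains $t_1$ and $\delta_1,\ldots,\delta_{k+1}$. Unitary
operators on $\cM$ extend to $\cA^r$ so as to fix $\delta_a$ and $t_a$, and
hence $e$.

Let $\cE$ be the additive group generated by the unitary operators on $\cM$.
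We claim that
\begin{equation}\label{rankone}
 yy'^*\in\cE\qquad\text{for all }y,y'\in\cM .
\end{equation}
Every complex number is a sum of numbers of modulus one, so $\cE$ is a
$*$-algebra over $\C[z_{j+1}^{\pm1},\ldots,z_d^{\pm1}]$. If $v\in\cM$ and
$v^*v=1$, then $I-2vv^*$ is unitary, so $vv^*\in\cE$. By polarization,
$\delta_p\delta_q^*\in\cE$ for $p,q\le k+1$. Now let $y\in\cM$ have entries
in $\cR_j$ and be orthogonal to these $\delta_p$. Scale it so that
$y^*y<1/2$ on the torus. By Corollary \ref{regular}(i) there is $\beta$ in
the span of $\delta_2,\ldots,\delta_{k+1}$ such that
$v=\delta_1/\sqrt2+\beta+y$ satisfies $v^*v=1$. Then
\[
 y\delta_1^*=\sqrt2\,\Bigl(I-\sum_{p\le k+1}\delta_p\delta_p^*\Bigr)
 vv^*\,\delta_1\delta_1^*\in\cE .
\]
For $\lambda\in\cR_j$ it follows that
$\lambda\delta_1\delta_1^*=(b^{-1}t_1\delta_1^*)^*(\lambda t_1\delta_1^*)$
belongs to $\cE$. Thus $y\delta_1^*\in\cE$ for all $y\in\cM$ with entries in
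$\cR_j$, and so for all $y\in\cM$. Adjoints and products give
\eqref{rankone}.

We shall also use the following consequence of \eqref{rules}. If a group of
unitary matrices contains some $E(e,y,\mu)$ for each $y$, then it contains
all of them. Indeed, for $\kappa=-\kappa^*$ the commutator of
transformations belonging to $\delta_1$ and $\kappa\delta_1/2$ is
$E(e,0,\kappa)$.

Fix $m$. Truncating the series for $\omega$ gives a vector $u$ in the
$\cD$-span of $\delta_a,t_a$ with $u\equiv e$ modulo $\tau^m$. Multiply $u$ by
$1-\tau^mq$, where $q\in\cL_{j+1}$ is uniformly close to $\tau^{-m}$ on the
torus. The congruence is preserved, and now $1-u^*u$ is strictly positive.
By Corollary \ref{regular}(ii), $1-u^*u=y_0^*y_0$ for some $y_0$ in the
span of $\delta_1,\ldots,\delta_{k+1}$. The vectors $v_\pm=y_0\pm u$ have
norm one. Modulo $\tau^m$ we have $y_0^*y_0\equiv1$ and
\[
 (I-2v_+v_+^*)(I-2v_-v_-^*)\equiv E(e,4y_0,8).
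\]
Consider the $y\in\cM/\tau^m\cM$ for which some $E(e,y,\mu)$ is the
reduction of a unitary matrix over $\cA$. By \eqref{rules} they form an
$\cE$-module. It contains $4y_0$, and applying $\frac14yy_0^*$ shows that it
contains every $y$. Hence all $E(e,y,\mu)$ over $\cA/\tau^m\cA$ lift to
unitary matrices over $\cA$. As $m$ was arbitrary, $\overline\Gamma$ contains
those defined over $\hA$.

Finally, let $\mathcal Y$ be the set of $y\in\cM\otimes\cK$ for which some
$E(e,y,\mu)$ lies in $\overline\Gamma$. It is an $\cE$-module containing
$\cM\otimes\hA$. By Corollary \ref{regular}(ii) there are $\theta,\eta$ in
the span of $\delta_1,\ldots,\delta_{k+1}$ with $\theta^*\theta=\tau$ and
$\eta^*\theta=1$. The reflection $I-2\theta\theta^*/\tau$ belongs to $\Gamma$
and fixes $e$, so $\mathcal Y$ is invariant under $\theta\theta^*/\tau$. For
$y\in\cM$ and $\alpha\in\hA$,
\[
 (y\eta^*)(\theta\theta^*/\tau)(\tau^{-m}\alpha\eta)=\tau^{-m-1}\alpha y .
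\]
Induction on $m$ gives $\mathcal Y=\cM\otimes\cK$, which proves the
proposition.
\end{proof}

We can now prove the first main result.

\begin{theorem}\label{main1}
Let $Q$ be a strictly positive $n\times n$ trigonometric polynomial on
$\T^d$. Then $Q=P^*P$ for an analytic polynomial $P$ of size
$(2n+3d-2)\times n$, which is left invertible over $\cL$. In particular, $Q$
is a sum of $3d$ hermitian squares of $n\times n$ polynomials, and of three
if $n\ge3d-2$.
\end{theorem}

\begin{proof}
Corollary \ref{regular}(ii), after adding zero rows, gives a left
invertible factor with $r$ rows over $\cA_{d-1}$. Suppose that $P$ is such a
factor over $\cA_{j+1}$. We construct one over $\cA=\cA_j$. Choose a strictly
positive $\tau\in\cL_{j+1}$ so that $P$ and a left inverse of $P$ are defined
over $\cA[1/\tau]$. We may assume that $\tau$ is not a unit, and use the
notation above.

Choose $s=s^*\in\cL$, invertible in $\cA[1/\tau]$, so that $P$, its left
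inverse, $x$, $h$, $b^{\pm1}$ and the $t_i$ are defined over $\cL[1/s]$. Then
\eqref{pairs} and \eqref{hyp} already hold over
\[
 \cL[1/s][\omega]\big/\bigl((1-\tau h)\omega^2-1\bigr),
\]
a finitely generated algebra of dimension at most $d$ which maps to $\cK$.
At each of its points $\mathrm{col}(e_i'^*)$ has rank $a=n+d$ and $P$ has
rank $n$. By Lemma \ref{gp} with $\rho=n-1$, there is a constant unitary $U$
such that $\mathrm{col}(e_i'^*UP)$ is left invertible. Replace $P$ by $UP$.

By Lemma \ref{normal} over $\cK$ and Proposition \ref{approx}, there is
$g\in\overline\Gamma$ such that $gP$ has the columns \eqref{nf}. Since $Q$ is
a Laurent polynomial, $gP$ has entries in $\hA$, and
$\mathrm{col}(e_i'^*)_{i=1}^n$ is a left inverse over $\hA$. Choose
$\gamma\in\Gamma$ so close to $g$ that the unitary matrix $\gamma g^{-1}$ has
entries in $\hA$. Then $\gamma P=(\gamma g^{-1})(gP)$ is defined and left
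invertible both over $\hA$ and over $\cA[1/\tau]$. By \eqref{intersect} its
entries lie in $\cA$. The ideal of $\cA$ generated by its $n\times n$ minors
contains a power of $\tau$ and is the unit ideal modulo $\tau$, so it is the
unit ideal. Thus $\gamma P$ is a left invertible factor of $Q$ over $\cA_j$.
After $d-1$ steps we reach $\cA_0=\cL$.
\end{proof}

For the second result we build the factor one column at a time. Each
column requires the solution of one quadratic equation, supplied by the
next proposition. We use two classical facts about a quadratic form over a
field (see \cite{Pf}). If the field has transcendence degree at most
$\delta$ over $\C$, then the form has a nontrivial zero when it has more
than $2^\delta$ variables (Tsen and Lang). If the field has transcendence
degree at most $\delta$ over $\R$, and $-1$ is a sum of squares in it, then
more than $2^{\delta+2}$ variables suffice (Elman and Lam \cite{EL}). The
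use of complex zeros to find pairs of real vectors of equal length is also
familiar from the latter result.

Let $2^e$ be the least power of two with $2^e\ge3d$, and put
\begin{gather*}
 m=(d+1)(2^d+1)+1,\qquad N_1=2^e(m+d+1),\qquad N_2=d(2^{d+1}+d+1),\\
 N=N_1+N_2,\qquad c_d=2N+d+1 .
\end{gather*}

\begin{proposition}\label{quadric}
Let $H$ be a strictly positive $\rho\times\rho$ matrix over $\cL$ whose rank
is at least $c_d$ everywhere on $(\C\setminus\{0\})^d$. Let $l\in\cL^\rho$
and $h=h^*\in\cL$. Suppose that at each point of $\T^d$ the left side of
\begin{equation}\label{eqn}
 y^*Hy+l^*y+y^*l=h
\end{equation}
is less than the right side for some $y\in\C^\rho$. Then \eqref{eqn} has a
solution $y\in\cL^\rho$.
\end{proposition}

\begin{proof}
Translating $y$ by a polynomial approximation of the minimizer $-H^{-1}l$,
we may assume that $h$ is strictly positive. A further translation by a
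small generic constant $c$ replaces $l$ by $l+Hc$. So by Lemma \ref{gp} we
may also assume that $l^*\kappa_0=1$ for some $\kappa_0\in\cL^\rho$.

We first pass to a diagonal equation. Put $V_1=I-\kappa_0l^*$. For
$i=1,\ldots,N$, suppose that $H_i=V_i^*HV_i$ has rank at least $c_d-2i>d$
everywhere, as it does for $i=1$. Choose a constant vector $c$ such that
$H_ic$ vanishes nowhere on $(\C\setminus\{0\})^d$, and such that
$f_i=c^*H_ic$ does not vanish identically on any irreducible component of
the common zero set of any subfamily of $f_1,\ldots,f_{i-1}$. Almost every
$c$ will do, by Lemma \ref{gp} and because $H_i$ is nowhere zero. Choose
$\kappa_i$ with $c^*H_i\kappa_i=1$, and set
\[
 v_i=V_ic,\qquad V_{i+1}=V_i(I-\kappa_ic^*H_i).
\]
Then $v_i^*HV_{i+1}=0$, and $H_{i+1}$ differs from $H_i$ by a matrix of rank
at most two. The $v_i$ are therefore $H$-orthogonal, and $l^*v_i=0$. The
$f_i=v_i^*Hv_i$ are strictly positive, and no $d+1$ of them have a common
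zero. It remains to solve
\begin{equation}\label{diag}
 \sum_{i=1}^Nf_i\,y_i^*y_i=h,\qquad y_i\in\cL .
\end{equation}

Call a vector \emph{real} if its entries are hermitian. Let $\varphi$ be a
diagonal symmetric bilinear form with strictly positive coefficients in
$\cR_d$, in at least $2p+m+d$ variables. We claim that there are $2p$
mutually orthogonal real vectors $u_1,u_1',\ldots,u_p,u_p'$ over $\cR_d$,
without zeros on $\T^d$, such that $\varphi(u_i,u_i)=\varphi(u_i',u_i')$.
Suppose fewer than $p$ pairs have been found. Adjoin $m$ further real
orthogonal vectors without zeros, one at a time. This is possible because
the orthogonal complement has dimension greater than $d$ at each step, so
by Sard's theorem the projection onto it of almost every constant real
vector has no zeros on $\T^d$. Let $g_1,\ldots,g_m$ be the values of the form
on the new vectors. Lemma \ref{universal} for $\cR_d$, with $\delta=d$,
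$u=2^d$ and $c=0$, gives a solution of $g_1+\sum_{i\ge2}g_ix_i^2=0$. The real
and imaginary parts of the vector with coordinates $(1,x_2,\ldots,x_m)$ are
orthogonal and of equal length, and the real part has no zeros. They form a
new pair, and the claim follows.

Thus $\varphi$ contains two orthogonal copies of a form of the same kind in
$p$ variables. Apply this $e$ times, beginning with
$\varphi(x,y)=\sum_{i\le N_1}f_ix_iy_i$, and clear denominators. We obtain
$\varphi$-orthogonal real vectors $u_1,\ldots,u_{3d}\in\cL^{N_1}$ with a common
strictly positive value $\varphi(u_i,u_i)=g\in\cL$. By the scalar case of
Theorem \ref{main1}, the first $N_1$ terms of \eqref{diag} represent $gq$ for
every strictly positive $q\in\cL$.

Let $\cS$ be the ring of real trigonometric polynomials modulo $g$. Its
dimension is at most $d-1$. Also $-1$ is a sum of squares in $\cS$, because
$g-\varepsilon$ is a sum of squares for small $\varepsilon>0$. Lemma
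\ref{universal}, with $\delta=d-1$, $u=2^{d+1}$ and $c=d$, gives real
trigonometric polynomials $y_i$, $i>N_1$, such that
\[
 h-\sum_{i>N_1}f_iy_i^2=gq\qquad\text{for some }q\in\cL .
\]
Multiply these $y_i$ by $1-gg'$, where $g'$ is a real trigonometric
polynomial close to $1/g$. This preserves their classes modulo $g$ and makes
them so small on $\T^d$ that the new $q$ is strictly positive. Representing
$gq$ by the first $N_1$ terms solves \eqref{diag}.
\end{proof}

Recall that $\nu(Q)=\max\{\dim\ker Q(z):z\in(\C\setminus\{0\})^d\}$. Put
$C_d=c_d+2d$, so that $C_d=O(d^22^d)$.

\begin{theorem}\label{main2}
Let $Q$ be a strictly positive $n\times n$ trigonometric polynomial on
$\T^d$. Then
\[
 Q=X^*X+Y^*Y,
\]
where $X$ and $Y$ are analytic polynomials, $X$ is $n\times n$ and invertible
over $\cL$, and $Y$ has $\nu(Q)+C_d$ rows.
\end{theorem}

\begin{proof}
Write $\nu=\nu(Q)$. By Lemma \ref{gp}, for generic constant $C$ and all $k$,
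the first $k$ columns of $QC$ have rank at least $k-\nu-d$ everywhere. For
each such $C$ and generic $C'$, the leading $k\times k$ block of $C'QC$ then
has rank at least $k-\nu-2d$ everywhere. The pairs $(C',C)$ with this last
property form a dense constructible set, which therefore contains a pair
$(C^*,C)$ with $C$ invertible. Replacing $Q$ by $C^*QC$, we may assume that
its leading blocks $Q^{(k)}$ satisfy $\nu(Q^{(k)})\le\nu+2d$.

We factor $Q^{(k)}$ by induction, starting with the empty matrix. Suppose
$Q^{(k)}=X^*X+Y^*Y$, with $X$ invertible over $\cL$ and $Y$ having $\nu+C_d$
rows. We seek $x$, $y$ and a constant $\varepsilon>0$ with
\[
 Q^{(k+1)}=\begin{pmatrix}Q^{(k)}&q\\q^*&f\end{pmatrix}
 =\begin{pmatrix}X&x\\0&\varepsilon\end{pmatrix}^*
  \begin{pmatrix}X&x\\0&\varepsilon\end{pmatrix}
 +\begin{pmatrix}Y&y\end{pmatrix}^*\begin{pmatrix}Y&y\end{pmatrix}.
\]
The off-diagonal entry determines $x=X^{*-1}(q-Y^*y)$. The remaining
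condition,
\[
 x^*x+y^*y=f-\varepsilon^2,
\]
has the form \eqref{eqn} with $H=I+ZZ^*$ and $Z=YX^{-1}$. At every complex
point the kernels of $I+ZZ^*$ and $I+Z^*Z=X^{*-1}Q^{(k)}X^{-1}$ have the same
dimension, so $\rank H\ge c_d$. At a point of $\T^d$ the minimum of
$x^*x+y^*y$ is $q^*(Q^{(k)})^{-1}q$. Since the Schur complement
$f-q^*(Q^{(k)})^{-1}q$ is strictly positive, Proposition \ref{quadric}
applies for small $\varepsilon$.
\end{proof}

\begin{corollary}\label{gen}
Among the strictly positive $n\times n$ trigonometric polynomials with a
given bound on the degree, all those outside a proper algebraic subset have
a polynomial factor with at most $n+\sqrt d+C_d$ rows. If
$n\ge\sqrt d+C_d$, they are sums of two hermitian squares.
\end{corollary}

\begin{proof}
For every Laurent polynomial matrix $Q$, Lemma \ref{gp} with $A=B=I$ gives
$\nu(Q+C)\le\sqrt d$ for generic constant $C$. So the constructible set on
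which $\nu\le\sqrt d$ is dense, and contains a nonempty Zariski open set.
\end{proof}

\section{Lower bounds for the number of rows}

The matrix examples rest on one observation. Let $\fp=\fp^*$ be a prime
ideal of $\cL$ with residue field $K$, and suppose that $Q=P^*P$ vanishes
modulo $\fp$, where $P$ has $r$ rows. The reduction $P_K$ of $P$ satisfies
$P_K^*P_K=0$, so
\begin{equation}\label{half}
 r\ge2\rank P_K .
\end{equation}
On the other hand, if $v,v'\in\cL_\fp^n$ reduce to vectors in $\ker P_K$,
then
\begin{equation}\label{second}
 v^*Qv'=(Pv)^*(Pv')\in\fp^2\cL_\fp .
\end{equation}
The first order terms of $Q$ along $\fp$ can thus force $\ker P_K$ to be
small.

\begin{theorem}\label{lower}
Let $r(n,d)$ be the least $r$ such that every strictly positive $n\times n$
trigonometric polynomial on $\T^d$ has a polynomial factor with $r$ rows.
\begin{enumerate}[(i)]
\item If $d\ge3$ and $n\le2^{d-2}$, then $r(n,d)\ge2n$. If in addition $n$ is
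odd, then $r(n,d)\ge2n+1$.
\item For all $n$, we have $r(n,d)\ge2n(d-1)/(d+1)$.
\item For all $n$, we have $r(n,d)\ge d/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) We use the Noether-Lefschetz theorem in the following form \cite{RS}.
Let $L$ be a very ample line bundle on a smooth projective threefold $V$,
with $K_V\otimes L$ globally generated. Then outside countably many proper
algebraic subsets of $|L|$, the surfaces $W\in|L|$ are smooth and
irreducible, and $\mathrm{Pic}\,V\to\mathrm{Pic}\,W$ is an isomorphism. Take
$V=(\mathbb P^1)^3$ and $L=\mathcal O(2,2,2)$, whose sections are the Laurent
polynomials with exponents in $\{-1,0,1\}^3$. The strictly positive ones form
an open subset of a real form of this space. So we can choose a strictly
positive $F\in\cL_3$ defining such a surface $W$.

There is no $\alpha\in\C(W)$ with $\alpha^*\alpha=-1$. For if there were, then
$\mathrm{div}\,\alpha=D-D^*$, where $D$ is the divisor of zeros and $D^*$ is
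its image under $z\mapsto1/\bar z$. The divisors $\{z_i=1\}$ generate
$\mathrm{Pic}\,W$ and are invariant under this map. Hence $D$ differs from an
invariant divisor by $\mathrm{div}\,q$ for some $q\in\C(W)$. Then
$\alpha=cq/q^*$ with $c$ constant, and $\alpha^*\alpha=|c|^2$, a
contradiction.

Take $\fp=F\cL$, so that $K=\C(W)(z_4,\ldots,z_d)$. The functions
$s_l=(z_l-z_l^{-1})/(2i)$, $l\ge4$, are hermitian local coordinates at
$z_l=1$. Expand elements of $\C(W)[z_4^{\pm1},\ldots,z_d^{\pm1}]$ as power series
in $s$. If $\alpha,\beta$ in this ring are not both zero, the preceding
paragraph shows that $\alpha^*\alpha+\beta^*\beta$ is nonzero and that its
lexicographically least monomial has even exponents. Let $\Delta$ be the
diagonal matrix of size $2^{d-2}$ in which each monomial $s^\epsilon$,
$\epsilon\in\{0,1\}^{d-3}$, occurs twice. Clearing denominators and comparing
parities of exponents, we see that $v^*\Delta v\ne0$ for every nonzero vector
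$v$ over $K$. In particular, $-1$ is not of the form $\alpha^*\alpha$ in $K$.

Let $\Delta_n$ be the leading $n\times n$ block of $\Delta$, and put
$Q=F\Delta_n+MF^2I$, which is strictly positive for a large constant $M$. If
$Q=P^*P$, then $\ker P_K=0$ by \eqref{second}, and $r\ge2n$ by \eqref{half}.
If $r=2n$, the standard hermitian form on $K^{2n}$ vanishes on an
$n$-dimensional subspace, so it is hyperbolic. Taking determinants gives
$(-1)^n=\alpha^*\alpha$ for some $\alpha\in K$, and so $n$ is even.

(ii) The polynomial $F=5-z_1-z_1^{-1}-z_2-z_2^{-1}$ is irreducible and
strictly positive. Take $\fp=(F,z_3-1,\ldots,z_d-1)$. The hermitian elements
$s_2=F$ and $s_l=(z_l-z_l^{-1})/(2i)$, $l\ge3$, give a basis of
$\fp\cL_\fp/\fp^2\cL_\fp$ over $K$. Put
\[
 Q=\sum_{l=2}^ds_lA_l+MF^2I,
\]
with generic constant hermitian matrices $A_l$ and with $M$ large. Suppose
$Q=P^*P$ and $\dim\ker P_K=k>0$. By \eqref{second}, there are two
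$k$-dimensional subspaces of $K^n$ which are orthogonal to each other for all
the bilinear forms $A_l$. By the Nullstellensatz there are two such subspaces
of $\C^n$. Pairs of subspaces depend on $2k(n-k)$ parameters, and each pair
imposes $(d-1)k^2$ independent linear conditions on the $A_l$. As these are
generic, $(d-1)k^2\le2k(n-k)$, that is, $k\le2n/(d+1)$. Now apply
\eqref{half}.

(iii) By considering one column of a factor of $qI_n$, it suffices to treat
the scalar $q=d+1-\frac12\sum_l(z_l+z_l^{-1})$. A factor with $r$ rows gives
$q=\sum_{i=1}^{2r}g_i^2$ with $g_i=g_i^*$. The set
$\Sigma=\{t\in\R^d:\sum_l\cosh t_l=d+1\}$ is a centrally symmetric sphere. For
$t\in\Sigma$, the polynomial $q$ vanishes at $z=e^t$ and its gradient does
not. Thus $g(e^t)\in\C^{2r}$ is nonzero with $\sum g_i(e^t)^2=0$, and so
$\im g(e^t)\ne0$. Since $g(e^{-t})=\overline{g(e^t)}$, this defines an odd map
$\Sigma\to\R^{2r}\setminus\{0\}$. The Borsuk-Ulam theorem gives $2r\ge d$.
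\end{proof}

Combining this with Theorem \ref{main1}, we obtain the following.

\begin{corollary}
If $n$ is odd and $3d-2\le n\le2^{d-2}$, then the least $k$ for which
\eqref{sos} holds for all strictly positive $n\times n$ polynomials is
exactly three. Moreover, $r(n,d)$ lies between two absolute constant
multiples of $n+d$, and $r(n,d)/n\to2$ when $d\to\infty$ and $n/d\to\infty$.
\end{corollary}

Part (ii) of Theorem \ref{lower} also shows that for $d\ge4$ the term
$\nu(Q)$ cannot be dropped from Theorem \ref{main2}, nor the exceptional set
from Corollary \ref{gen}.

We have not found the best dependence on $d$. For scalars, our results place
the number of squares between $d/2$ and $3d$, and we do not know whether
$C_d$ must grow exponentially. We have also made no attempt to estimate the
degrees of the factors.

\end{document}
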